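\documentclass[10pt]{article}
\usepackage{mathptmx}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{uniform}{Uniform Bounded Image Theorem}
\newtheorem*{sharp}{Logarithmic Flexibility}
\newtheorem*{vol}{Effective Volume Estimate}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dee}{\mathrm d}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Ext}{Ext}
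\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\textbf{Skinning maps are uniformly bounded}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\small
Yea, but not change his spots.

\hfill ---Shakespeare, \textit{Richard II}, Act I, Scene 1
\end{quote}

\bigskip
\noindent
Let $M$ be a complete oriented hyperbolic $3$--manifold of finite volume with nonempty totally geodesic boundary $\Sigma$. The boundary may be disconnected, and cusps of either rank are allowed. By W. Thurston's work, every acylindrical pared manifold with a boundary component of negative Euler characteristic off the paring locus carries such a structure.

The quasiconformal deformations of $M$ are parameterized by the Teichm\"uller space $\T(\Sigma)$. In the deformation with conformal boundary $X$, each boundary subgroup is quasifuchsian, and so uniformizes a second Riemann surface besides a component of $X$. These second surfaces are the coordinates of Thurston's \textbf{skinning map}
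\[
\sigma_M \colon \T(\Sigma) \to \T(\overline\Sigma).
\]
Note that $\sigma_M(\Sigma)=\overline\Sigma$. We use the Teichm\"uller metric, taking the maximum over the components.

Thurston's Bounded Image Theorem says that $\diam(\sigma_M)$ is finite; see \cite{kent,bbcm}. The main estimate of Kent's paper \cite{kent} bounds this diameter, for closed $\Sigma$, by an unspecified function of the volume of $M$. That paper also records the following question, which has since been stated as a conjecture \cite{bkm,lz}.

\begin{question}[Minsky]
Does the topological type of $\partial M$ alone give an upper bound for $\diam(\sigma_M)$?
\end{question}

There are three further results in this direction. Kent and Minsky \cite{km} bound the diameter when $\Sigma$ has a deep collar, with constants depending on the genus and injectivity radius of $\Sigma$. Bromberg, Kent, and Minsky \cite{bkm} bound the image of a thick Teichm\"uller geodesic in terms of its thickness and the topology of $\Sigma$. Luo and Zhang \cite{lz} prove the conjecture for acylindrical reflection groups, on the locus of deformations that respect the reflections.

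We answer the question in general. Put
\[
\kappa=\kappa(M)=1+\max\{\,|\chi(S)| : S \text{ is a component of } \Sigma\,\}\ \geq 2 .
\]

\begin{uniform}
There is a universal constant $C$ such that
\[
\diam(\sigma_M)\leq C\log\kappa(M)
\]
for every $M$ as above.
\end{uniform}

\noindent The bound does not depend on the number of boundary components or on any injectivity radius. Its order of growth is the correct one---see Section \ref{sharpness}.

\begin{sharp}
For every $g\geq2$ there is a compact $M$, of volume at most $4g$, whose totally geodesic boundary is connected of genus $g$ and for which $\diam(\sigma_M)\geq\frac14\log g-1$.
\end{sharp}

\noindent So the supremum of the skinning diameters in genus $g$ is comparable to $\log g$ as $g$ grows. We also show there that the maximum in the definition of $\kappa$ is needed: the genus of one component does not bound the corresponding coordinate of $\sigma_M$.

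The upper bound and the thickness in Kent's Volume Estimate now take an explicit form---see Section \ref{volume}.

\begin{vol}
If $\Sigma$ is closed and $M$ has volume $V$, then $\diam(\sigma_M)\leq C\log(2+V)$, and every surface in the image of $\sigma_M$ has injectivity radius at least $(2+V)^{-C}$. Here $C$ is universal.
\end{vol}

The theorem also locates the solution of Thurston's gluing problem for acylindrical pieces. If $\tau$ is a gluing map and $X=\tau_*\sigma_M(X)$, then $X$ lies within $C\log\kappa$ of $\tau_*\overline\Sigma$.

\bigskip
\noindent The proof takes place on the sphere at infinity, and goes roughly as follows.

A skinning surface is covered, up to measure zero, by the images of components of the domain of discontinuity. These are Thurston's leopard spots. On $\overline\Sigma$ the spots are round, and on $Y=\sigma_M(X)$ they may be very wild. We convert a conformal metric on $Y$ into a system of tolls, payable on crossing the boundary of a spot. Tolls survive a homeomorphism, and on $\overline\Sigma$ roundness turns them into an estimate of extremal length.

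The natural toll for a spot is its diameter, but we have no uniform bound for the sum of the squares of the diameters. So most spots must be free of charge. Suppose a curve $J$ is far from straight, and a path passes through a tiny hole deep inside the convex hull of $J$. The path must then cross $J$ or make a detour, and in either case it has already paid for the hole. The spots inside such holes may be ignored, and those that remain are square summable.

A spot need not be far from straight. Its stabilizer, however, always contains an element of displacement about $\log\kappa$ or less, and we use this element to swell the spot to a curve that is crooked on $Y$ and still round on $\overline\Sigma$. The same elements, with J\o rgensen's inequality, keep the spots from crowding together. Every loss in the argument is a power of $\kappa$.

\bigskip
\noindent Several of these ideas come from elsewhere. Charging tolls on complementary components is O. Schramm's transboundary extremal length \cite{schramm}; for sets of measure zero it is the carpet modulus of Bonk and Merenkov \cite{bm}. Luo and Zhang \cite{lz} bound skinning maps of reflection groups by comparison with a discrete extremal length. The strategy of waiving the tolls on components overshadowed by larger ones, and recovering the loss from detours, is due to Esmayli and Rajala \cite{er}, who use it for domains bounded by quasitripods; see also \cite{lr}. Proposition \ref{detour} is a variant of their estimate, which we prove from scratch because we need polynomial constants and barriers that are not themselves spots. The lower bound is a quantitative form of Kent's argument for flexible manifolds \cite{kent}.

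We do not find the best coefficient of $\log\kappa$. Our groups are torsion free, so the reflection groups of \cite{lz} that contain rotations are not covered.

\section{Preliminaries}\label{prelim}

The letters $C$ and $c$ denote positive universal constants, which may change from line to line. Since $\kappa\geq2$, constant factors may be absorbed into $\kappa^C$. We write $B(x,r)$ for a closed Euclidean disk and $U(z,r)$ for an open hyperbolic disk. Hyperbolic distance and area are $\dee$ and $\dee A$.

We often use Koebe's estimate: the density $\rho$ of the hyperbolic metric on a simply connected domain $V\subsetneq\C$ satisfies
\begin{equation}\label{koebe}
\frac{1}{2\dist(z,\partial V)}\leq\rho(z)\leq\frac{2}{\dist(z,\partial V)} .
\end{equation}

\subsection{Spots}

Let $\Gamma$ be the Kleinian group of $M$. Its domain of discontinuity is a union of round disks, and its limit set has zero area \cite{ahlfors}. Fix $X$ in $\T(\Sigma)$, and let $f\colon\widehat\C\to\widehat\C$ be a quasiconformal map conjugating $\Gamma$ to the group $\Gamma_X$ with conformal boundary $X$. We are free to compose $f$ with a M\"obius transformation, and call this a choice of coordinate.

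A \textbf{spot} is a set $K=f(D_K)$, where $D_K$ is the closure of a component of the domain of discontinuity of $\Gamma$. Spots are closed Jordan domains with disjoint interiors. No point lies in three of them, and only finitely many have spherical diameter above a given positive number, because the same is true of the round disks $D_K$.

Let $\Gamma_K$ be the stabilizer of $K$ in $\Gamma_X$. The fixed points of its nontrivial elements lie in $\partial K$, and $(\widehat\C-K)/\Gamma_K$ is a hyperbolic surface of area at most $2\pi(\kappa-1)$.

Fix a spot $K_0=f(D_0)$, and put
\[
\Omega=\widehat\C-K_0,\qquad G=\Gamma_{K_0},\qquad \Delta=\widehat\C-D_0,\qquad \Gamma_0=f^{-1}Gf .
\]
Then $Z=\Delta/\Gamma_0$ is a component of $\overline\Sigma$, and $Y=\Omega/G$, marked by $f$, is the corresponding component of $\sigma_M(X)$.

For $K\neq K_0$, the set $D_K\cap\Delta$ is a hyperbolic disk or a horodisk. Let $\Pi_K$ be its stabilizer in $\Gamma_0$. The interior of $D_K/\Pi_K$ embeds in $Z$, and so has area less than $2\pi\kappa$. It follows that $\Pi_K$ is trivial for a disk, and is infinite cyclic and parabolic for a horodisk. We put $G_K=f\Pi_Kf^{-1}$.

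A rectifiable path is \textbf{generic} if it spends zero length in the limit set of $\Gamma_X$. Given a path $\beta$ and a set $J$, we write $\#(\beta,J)$ for the number of times at which $\beta$ lies in $J$. Rectifiable paths are parameterized by arclength.

\subsection{Quadratic differentials}

Let $q$ be an integrable holomorphic quadratic differential on a hyperbolic surface $F$ of finite area, with norm $\|q\|=\int_F|q|$. We use the same letter for its lift to the universal cover, where $\ell_q$ and $\dee_q$ denote length and distance in the metric $|q|^{1/2}$. Let
\[
\langle q\rangle=|q|^{1/2}/\rho
\qquad\text{and}\qquad
m_q(z)=\sup_{U(z,3)}\langle q\rangle .
\]
The mean value inequality gives $m_q(z)^2\leq C\int_{U(z,4)}|q|$. Integrating over a fundamental domain,
\begin{equation}\label{maximal}
\int_F m_q^2\,\dee A\leq C\|q\| .
\end{equation}

\begin{lemma}\label{circles}
Let $\varphi$ be an integrable holomorphic quadratic differential on $Z$. Let $D\subset\Delta$ be a hyperbolic disk and $\Pi$ the trivial group, or let $D$ be a horodisk and $\Pi<\Gamma_0$ a cyclic parabolic group preserving it. Then
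\[
\ell_\varphi(\partial D/\Pi)^2\leq C\big(1+\area(D/\Pi)\big)\int_{D/\Pi}m_\varphi^2\,\dee A .
\]
\end{lemma}
\begin{proof}
Let $r\leq\infty$ be the radius of $D$ and $s=\frac12\min\{r,1\}$. The inward normal segments of length $s$ sweep out a collar of $\partial D$ with Jacobian at least $c$. Along the segment from $x$ we have $m_\varphi\geq\langle\varphi\rangle(x)$. So $s\,\ell_\varphi(\partial D/\Pi)\leq C\int_{D/\Pi}m_\varphi\,\dee A$. Now apply the Cauchy--Schwarz inequality, noting that $\area(D/\Pi)/s^2\leq C(1+\area(D/\Pi))$.
\end{proof}

We need three classical facts.

First, let $\alpha$ be an essential nonperipheral simple closed curve on $F$. There is a \textbf{Jenkins--Strebel differential} $q$ whose closed trajectories are homotopic to $\alpha$ and fill a cylinder of full measure. If the cylinder has height $H$ and circumference $L$, the extremal length of $\alpha$ is
\begin{equation}\label{js}
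\Ext_F(\alpha)=\|q\|/H^2=L^2/\|q\| .
\end{equation}
In the universal cover, trajectories minimize $\dee_q$--distance. See Sections 16 and 21 of \cite{strebel}.

Second, we have Kerckhoff's formula \cite{kerckhoff,gm}, in which the supremum is over all such $\alpha$:
\begin{equation}\label{kerckhoff}
\dee_{\T}(Z,Y)=\frac12\log\sup_\alpha\frac{\Ext_Y(\alpha)}{\Ext_Z(\alpha)} .
\end{equation}

Third, the Fej\'er--Riesz inequality \cite[Theorem 3.13]{duren} says that if $\psi$ is holomorphic in the unit disk and continuous on its closure, then the integral of $|\psi|^{1/2}$ along a diameter is at most half its integral around the circle. So, if $q$ is holomorphic near a smooth closed Jordan domain $V$, any two points of $V$ are joined in $V$ by a path of $q$--length at most $\frac12\ell_q(\partial V)$.

\section{Swelling}\label{swelling}

Fix a coordinate. The \textbf{norm} of a M\"obius transformation is the operator norm of a representative $(a_{ij})$ in $\mathrm{SL}_2\C$. If $\gamma$ does not fix $\infty$, then
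\[
\gamma(z)=\gamma(\infty)-\frac{u}{z-w},\qquad w=\gamma^{-1}(\infty),
\]
and $R(\gamma)=|u|^{1/2}=1/|a_{21}|$ is the radius of its isometric circle. We have
\begin{equation}\label{difference}
\gamma(z)-\gamma(z')=\frac{u\,(z-z')}{(z-w)(z'-w)} ,
\end{equation}
and the two fixed points, counted with multiplicity, have sum $w+\gamma(\infty)$.

\begin{lemma}\label{count}
Let $T\geq1$.
\begin{enumerate}
\item At most $CT^{32}$ spots are preserved by a nontrivial element of $\Gamma_X$ of norm at most $T$.
\item Given a disk $B(x,r)$, at most $CT^{32}$ spots are preserved by a nontrivial $\gamma$ in $\Gamma_X$ whose fixed points lie in $B(x,r)$ and which has $R(\gamma)\geq r/T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that matrices $A$ and $A'$ of norm at most $T$ represent nontrivial elements of $\Gamma_X$, and that $\|A-A'\|\leq cT^{-3}$. Then $E=A^{-1}A'$ is within $cT^{-2}$ of the identity, and $AE^{-1}A^{-1}$ is within $c$ of it. For small $c$ we get
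\[
|\tr^2E-4|+|\tr[E,A]-2|<1 ,
\]
so $\langle A,A'\rangle$ is elementary by J\o rgensen's inequality \cite{jorgensen}. As $\Gamma_X$ is torsion free, $A$ and $A'$ have the same fixed points.

Cover the ball of radius $T$ in the space of matrices by $CT^{32}$ sets of diameter $cT^{-3}$. The spots preserved by nontrivial elements in one of these sets have a point in common, so there are at most two of them. This proves the first part.

For the second, conjugate by a similarity so that $B(x,r)$ is the unit disk. Then $|a_{21}|\leq T$. The fixed points have sum $(a_{11}-a_{22})/a_{21}$ and product $-a_{12}/a_{21}$, and the determinant is one. So $\gamma$ has norm at most $CT$.
\end{proof}

Let $\lambda=64\kappa^4$.

\begin{lemma}\label{short}
If $K$ is a spot not containing $\infty$, there is a nontrivial $\gamma$ in $\Gamma_K$ with
\[
\diam K\leq\lambda R(\gamma)\qquad\text{and}\qquad\dist(\gamma^{-1}(\infty),K)\leq R(\gamma).
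\]
\end{lemma}
\begin{proof}
An embedded disk of radius $r$ in $(\widehat\C-K)/\Gamma_K$ has $\cosh r\leq\kappa$, by the area bound. So there is a nontrivial $\gamma$ in $\Gamma_K$ such that $w=\gamma^{-1}(\infty)$ is within $2\log2\kappa$ of $\infty$ in the hyperbolic metric of $\widehat\C-K$.

Let $a$ be a point of $K$ nearest $w$, let $s=|w-a|$, and choose $b$ in $K$ with $|a-b|\geq\frac12\diam K$. Then $|w-b|\geq\frac12|a-b|\geq\frac14\diam K$. The map $z\mapsto(z-a)/(z-b)$ carries $\widehat\C-K$ to a simply connected domain omitting $0$ and $\infty$, where $\rho(z)\geq1/(2|z|)$ by \eqref{koebe}. It sends $\infty$ to $1$. Hence $s/|w-b|\geq(2\kappa)^{-4}$, and so $\diam K\leq\lambda s$.

By \eqref{difference}, $\diam\gamma(K)\leq(R(\gamma)/s)^2\diam K$. Since $\gamma(K)=K$, we have $s\leq R(\gamma)$.
\end{proof}

\begin{lemma}[Swelling]\label{swell}
There is a number $\delta$, depending only on $\kappa$, with $\kappa^{-C}\leq\delta\leq\frac1{10}$ and the following property. If $K$ is a spot not containing $\infty$, there are a nontrivial $\gamma_K$ in $\Gamma_K$, a disk $B_K=B(x_K,r_K)$, and a Jordan curve $J_K$ such that
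\begin{enumerate}
\item $K\cup J_K\subset B_K$ and $R(\gamma_K)\geq\delta r_K$;
\item $f^{-1}(J_K)$ is a round circle;
\item the Euclidean convex hull of $J_K$ contains $B(x_K,\delta r_K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma=\gamma_K$ be given by Lemma \ref{short}. After a similarity, $R(\gamma)=1$ and the fixed points of $\gamma$ have midpoint $0$. Then $K\subset B(0,\lambda)$, and
\[
(\gamma(z)+w)(z-w)=-u,\qquad|u|=1,\qquad|w|\leq2\lambda .
\]

The transformation $f^{-1}\gamma f$ preserves the round disk $D_K$, so it is conjugate to $z\mapsto kz$ with $k>0$, or to $z\mapsto z+1$. It thus preserves each circle in a pencil that contains $\partial D_K$, covers the sphere, and consists of circles through the fixed points. Move through this pencil from $\partial D_K$ to the circle containing $f^{-1}(\infty)$. The maximum of $|z|$ on the $f$--image of the circle varies continuously from at most $\lambda$ to $\infty$. Let $J=J_K$ be an image for which it equals $10\lambda$.

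The curve $J$ is $\gamma$--invariant and contains the fixed points of $\gamma$, so its convex hull contains $0$. On $J$ we have $|z\pm w|\leq12\lambda$. By invariance, we then also have
\begin{equation}\label{poles}
|z\pm w|\geq1/(12\lambda)\qquad\text{for all } z \text{ in } J .
\end{equation}

Suppose that $J$ lies in a strip of width $t\leq1$. After a rotation, $|\im z|\leq t$ on $J$ and the real parts of the points of $J$ cover $[0,9\lambda]$. Choose $z_0,z_1,z_2$ in $J$ with real parts $0,1,2$. For $j=1,2$, we have $|z_0-z_j|\geq1$, and $|\gamma(z_0)-\gamma(z_j)|\geq(12\lambda)^{-2}$ by \eqref{difference}. Both differences have imaginary part at most $2t$ in size, so their arguments are $O(\lambda^2t)$ modulo $\pi$. Comparing \eqref{difference} for $j=1$ and $j=2$, we find that $z_1-w$ and $z_2-w$ have the same argument modulo $\pi$, up to $O(\lambda^2t)$. Therefore
\[
O(\lambda^4t)=\im\big((z_2-w)\overline{(z_1-w)}\big)=\im\big((z_2-z_1)\overline{(z_1-w)}\big)=\im w+O(\lambda t).
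\]
One of $\pm w$ has real part in $[0,2\lambda]$, and the point of $J$ with that real part is within $O(\lambda^4t)$ of it. By \eqref{poles}, $t\geq c\lambda^{-5}$.

A planar convex set of width $t$ contains a disk of radius $t/3$. So the convex hull of $J$ contains a disk of radius $c\lambda^{-5}$. Let $x_K$ be its center, let $r_K=20\lambda$, and let $\delta=c\lambda^{-6}$ for a suitable $c$.
\end{proof}

\section{Detours}\label{detours}

This section concerns only plane geometry.

\begin{proposition}\label{detour}
Let $0<\delta\leq\frac1{10}$ and $P\geq2$. Let $B_i=B(x_i,r_i)$ be countably many disks in $B(0,3)$ with $r_i\leq\frac14$. Suppose that each $B_i$ contains a closed Jordan domain $K_i$ and a Jordan curve $J_i$, and that
\begin{itemize}
\item the $K_i$ have disjoint interiors;
\item the convex hull of $J_i$ contains $B(x_i,\delta r_i)$;
\item for every $r$, a disk of radius $r$ contains $x_i$ for at most $P$ indices with $r\leq r_i\leq2r$.
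\end{itemize}
Then there are sets of indices $\cE$ and $\cS=\cS_1\sqcup\cS_2\sqcup\cdots$ with the following properties.
\begin{enumerate}
\item The disks indexed by any one $\cS_k$ are disjoint, and
\[
\sum_{i\in\cE}r_i^2\leq(P/\delta)^C,\qquad\sum_k\Big(\sum_{i\in\cS_k}r_i^2\Big)^{1/2}\leq\delta^{-C}.
\]
\item Let $\beta$ be a rectifiable path whose endpoints are at least $1$ apart, and which lies in the interior of some $K_i$ at almost every time. Then
\[
\sum_{i\in\cE}r_i\,\#(\beta,\partial K_i)+\sum_{i\in\cS}r_i\,\#(\beta,J_i)\geq\frac1{16}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\epsilon=(\delta/60)^2$ and $\theta=\delta/80$. Let $O_i=B(x_i,\epsilon r_i)$, and let $2B_i=B(x_i,2r_i)$. Only finitely many radii exceed a given positive number, so we may order the indices so that $r_1\geq r_2\geq\cdots$.

\medskip\noindent\textit{The holes.}
Going through the indices in order, put $i$ into $\cS$ unless there is a $j<i$ in $\cS$ such that
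\begin{enumerate}
\item[(a)] $2B_i$ meets $O_j$, or
\item[(b)] $2B_i$ meets $2B_j$ and $r_i>\theta r_j$.
\end{enumerate}
The disks $O_j$ with $j$ in $\cS$ are the \textbf{holes}. They are disjoint, so $\sum_{\cS}r_j^2\leq9/\epsilon^2$. Let $\cE$ be the set of $i$ such that $B_i$ is contained in no hole.

Fix $j$ in $\cS$, and consider the indices $i$ in $\cE$ that $j$ excludes from $\cS$ and for which $2^{-k-1}<r_i/r_j\leq2^{-k}$. In case (a), the disk $2B_i$ meets the circle $\partial O_j$, so there are at most $CP2^k$ such indices. In case (b) there are at most $CP4^k$, and $2^k<1/\theta$. Summing over $k$, the indices excluded by $j$ contribute at most $CP\log(1/\theta)\,r_j^2$ to $\sum_{\cE}r_i^2$. Summing over $j$ gives the first bound.

Going through $\cS$ in order, put $i$ into the first $\cS_k$ that contains no $j<i$ with $B_j\cap B_i\neq\emptyset$. Let $a_k=\sum_{\cS_k}r_i^2$ and $s_k=a_k+a_{k+1}+\cdots$. Every hole indexed by an $\cS_l$ with $l\geq k$ lies in $B(x_j,3r_j)$ for some $j$ in $\cS_k$. So $\epsilon^2s_k\leq9a_k$, which says that $s_{k+1}\leq(1-\epsilon^2/9)s_k$. Hence $\sum_k\sqrt{a_k}\leq C\epsilon^{-3}$, and the first part is proven.

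\medskip\noindent\textit{Links and prices.}
Let $\beta\colon[0,\ell]\to\C$ be as in the second part, and let $W_\cE$ and $W_\cS$ be the two sums there. Choose finitely many components of the sets $\beta^{-1}(\operatorname{int}K_i)$ that cover $[0,\ell]$ up to measure $\frac18$. Their endpoints cut $[0,\ell]$ into finitely many closed intervals, the \textbf{links}. For a link $e$, write $|e|=\diam\beta(e)$.

A link is \textbf{free} if it is the closure of a chosen component belonging to some $i$ outside $\cE$. It is then mapped into a hole. All other links are \textbf{paid}. As $\diam K_i<1$, every component of $\beta^{-1}(\operatorname{int}K_i)$ has an endpoint in $\beta^{-1}(\partial K_i)$, so there are at most $2\,\#(\beta,\partial K_i)$ of them. Thus
\begin{equation}\label{initial}
\sum_{e\ \mathrm{paid}}|e|\leq\tfrac18+4W_\cE .
\end{equation}
Give a paid link the \textbf{price} $|e|$, and a free link the price zero.

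We now eliminate the free links. Treat the finitely many holes $O_i$ containing the image of a free link in \textit{decreasing} order of $i$. For each component $I$ of $\beta^{-1}(\operatorname{int}2B_i)$ that contains a free link mapped into $O_i$, merge all the links contained in $\overline I$ into a single paid link. If $a$ and $b$ are the images of its endpoints, give it the price $|a-b|$. At every stage, the price of a paid link is at least the distance between the images of its endpoints. At the end all links are paid, so the total price is at least $1$.

Consider one merger, and write $r=r_i$. The untreated holes have smaller index, so they miss $2B_i$ by (a). A link that meets $I$ and was made in an earlier merger is mapped into some $2B_j$ with $j>i$, so its image has diameter at most $4\theta r=\delta r/20$ by (b). The remaining links that meet $I$ are original paid links and free links mapped into $O_i$.

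Let $p$ be the total price of the links being merged. Jumping across $O_i$ from the start of the first free link to the end of the last, we see that $|a-b|\leq p+2\epsilon r$. So the merger raises the total price by at most $2\epsilon r$. In the same way, if $z$ is the image of an endpoint of one of the links being merged, then
\begin{equation}\label{ellipse}
|a-z|+|z-b|\leq p+4\epsilon r .
\end{equation}

Call the merger \textbf{exceptional} if $I$ contains $0$ or $\ell$, or if $I$ meets an original paid link $e$ with $|e|>\delta r/20$.

\begin{claim}
If a merger raises the total price and is not exceptional, then $\beta(I)$ meets $J_i$.
\end{claim}

Indeed, every link meeting $I$ now has image of diameter at most $\delta r/20$. The ends of $I$ are mapped to the circle $\partial(2B_i)$, so $a$ and $b$ are within $\delta r/20$ of that circle. Since $p<|a-b|\leq4r$, inequality \eqref{ellipse} puts each $z$ in an ellipse with foci $a$ and $b$ and semiminor axis at most $3\sqrt\epsilon\,r=\delta r/20$. So each $z$ is within $\delta r/20$ of the segment $[a,b]$, and the whole image of the new link is within $\delta r/10$ of it. One of the points $z$ lies in $O_i$, so $x_i$ is also within $\delta r/10$ of the segment.

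Choose Euclidean axes so that $a$ and $b$ are real and $\re x_i=0$. Then $a$ and $b$ lie on opposite sides of the strip $|\re z|\leq r$, which contains $J_i$, and $\beta$ joins them within the strip $|\im z|\leq\delta r/10$. The convex hull of $J_i$ contains $B(x_i,\delta r)$, so $J_i$ has points both above and below the second strip. Therefore $\beta$ crosses $J_i$, which proves the claim.

\medskip\noindent\textit{The total.}
By the claim, the mergers that are not exceptional raise the total price by at most $2\epsilon W_\cS$.

In an exceptional merger, $I$ contains $0$, or $\ell$, or an endpoint of an original paid link $e$ with $r<20|e|/\delta$. (The interval $I$ contains a free link, so it does not lie inside $e$.) For a given time $t$, each index $i$ has at most one $I$ containing $t$. By (b), the radii of the $i$ in $\cS$ with $\beta(t)\in2B_i$ decrease at least by the factor $\theta$, so those not exceeding $s$ have sum at most $2s$. The mergers at $0$ and $\ell$ thus raise the price by at most $2\epsilon\leq\frac14$. Those charged to the two ends of $e$ raise it by at most $160\,\epsilon|e|/\delta\leq|e|$. With \eqref{initial},
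\[
1\leq2\big(\tfrac18+4W_\cE\big)+\tfrac14+2\epsilon W_\cS\leq\tfrac12+8(W_\cE+W_\cS). \qedhere
\]
\end{proof}

\section{Tolls}\label{tolls}

Let $\eta=1/250$. A spot $K\neq K_0$ is \textbf{small} if it lies in $\Omega$ and has hyperbolic diameter at most $\eta$ there. Otherwise it is \textbf{large}. Only finitely many large spots meet a given compact subset of $\Omega$.

\subsection{Small spots}

\begin{lemma}\label{small}
For each $y$ in $\Omega$ there is a countable family $\cD_y$ of pairs $(D,t)$, with $D$ a closed hyperbolic disk in $\Delta$ and $t>0$, such that the following hold.
\begin{enumerate}
\item Each $D$ has hyperbolic area at most $\kappa^C$.
\item For every absolutely continuous measure $\omega$ on $\Delta$,
\[
\sum_{\cD_y}t\,\omega(D)^{1/2}\leq\kappa^C\,\omega\big(f^{-1}U(y,1)\big)^{1/2}.
\]
\item If $\beta$ is a generic path in $\Omega$ from $U(y,\eta)$ to $\partial U(y,\frac12)$ that meets no large spot, then
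\[
\sum_{\cD_y}t\,\#\big(\beta,f(\partial D)\big)\geq1 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the coordinate so that $\infty$ is interior to $K_0$, $y=0$, and $\dist(0,K_0)=100$. By \eqref{koebe}, we have $1/220\leq\rho\leq1/45$ on $B(0,10)$. So $U(0,\eta)\subset B(0,1)$ and $B(0,3)\subset U(0,\frac12)$, and a small spot that meets $B(0,2)$ lies in $B(0,3)$.

Apply Lemma \ref{swell} to the small spots that meet $B(0,2)$. Let $\cK$ be the set of those with $r_K>\frac14$. The second part of Lemma \ref{count} shows that $\cK$ has at most $\kappa^C$ elements. It also shows that the remaining triples $(B_K,K,J_K)$ satisfy the hypotheses of Proposition \ref{detour} with $P=\kappa^C$. Let $\cE$ and $\cS$ be the resulting sets of spots.

For $K$ in $\cS$, let $K^*\subset B_K$ be the closed Jordan domain bounded by $J_K$. Then $f^{-1}(K^*)$ is a closed round disk in $\Delta$. Let $\cD_y$ consist of
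\[
(D_K,1)\ \text{ for } K\in\cK,\qquad(D_K,16r_K)\ \text{ for } K\in\cE,\qquad(f^{-1}K^*,16r_K)\ \text{ for } K\in\cS .
\]

A path as in the third part is not contained in a small spot. If it meets a spot in $\cK$, it therefore meets the boundary of that spot. If not, Proposition \ref{detour} applies to a subpath joining $B(0,1)$ to $\partial B(0,2)$ inside $B(0,2)$. This proves the third part.

All the disks lie in $f^{-1}U(y,1)$. Those coming from $\cK$, from $\cE$, or from any one $\cS_k$ have disjoint interiors. Applying the Cauchy--Schwarz inequality to each of these families, and adding, gives the second part.

The disks $D_K$ have area less than $2\pi\kappa$. To bound the area of $f^{-1}(K^*)$, it is enough to show that $K^*$ meets at most $\kappa^C$ of its $G$--translates, for then $f^{-1}(K^*)\to Z$ is at most $\kappa^C$--to--one. Rescale so that $B_K$ is the unit disk. As in the proof of Lemma \ref{count}, the norm of $\gamma_K$ is at most $C/\delta$.

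Suppose that $h=(a_{ij})$ lies in $G$ and that $z$ and $h(z)$ both lie in $B_K$. Let $j=a_{21}z+a_{22}$. Then $|j|^{-2}=|h'(z)|=\rho(z)/\rho(h(z))$ lies between $\frac15$ and $5$. The pole of $h$ lies in $K_0$, at distance at least $1$ from $z$, so $|a_{21}|\leq|j|$. The identities $a_{11}=a_{21}h(z)+1/j$ and $a_{11}z+a_{12}=j\,h(z)$ now show that $h$ has norm at most $C$. So the spot $hK$ is preserved by the element $h\gamma_Kh^{-1}$, of norm at most $C/\delta$. Different $h$ give different spots, as $G_K$ is trivial. By Lemma \ref{count}, there are at most $\kappa^C$ such $h$.
\end{proof}

\subsection{Large spots}

For a large spot $K$, let $V_K$ be the open hyperbolic $1$--neighborhood of $K\cap\Omega$ in $\Omega$. We have not bounded the hyperbolic diameter of $K$, and it is infinite when $K$ touches $K_0$. We estimate the size of $V_K$ by going around it.

\begin{lemma}\label{large}
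Let $q$ be an integrable holomorphic quadratic differential on $Y$, and let $\tau_K$ be the $\dee_q$--diameter of $V_K$. Summing over the $G$--orbits of large spots,
\[
\sum_K\tau_K\leq\kappa^C\|q\|^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $A_K=\{z\in\Omega:1<\dee(z,K\cap\Omega)<2\}$. We first show that a point $y$ lies in at most $\kappa^C$ of the sets $A_K$.

Choose the coordinate so that $\infty$ is interior to $K_0$, $y=0$, and $\dist(0,K_0)=1$. By Koebe's distortion theorem there is a universal $c<1$ such that
\[
B(0,c)\subset U(0,1),\qquad U(0,2)\subset B(0,1/c),\qquad B(z,c)\subset U(z,\eta/2)\ \text{ for } z\in U(0,2).
\]
Suppose that $0\in A_K$. Then $K$ misses $B(0,c)$ and contains a point $z$ of $U(0,2)$. Being large and connected, it also contains a point at Euclidean distance $c$ from $z$. In the coordinate $1/z$, the spot $K$ therefore lies in $B(0,1/c)$ and has diameter at least $c^3/2$. By Lemmas \ref{short} and \ref{count}, there are at most $\kappa^C$ such spots.

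We next show that
\begin{equation}\label{around}
\tau_K\leq C\int_{A_K/G_K}\langle q\rangle\,\dee A .
\end{equation}
The surface $\Omega/G_K$ is a disk or a punctured disk. In the second case $(K\cap\Omega)/G_K$ is a neighborhood of the puncture, and we fill the puncture in. In either case $A_K/G_K$ is relatively compact.

Approximate the distance to $K$ within $\frac1{10}$ by a smooth function with gradient at most $2$. By the coarea formula and Sard's theorem, it has a regular level set in $A_K/G_K$, at a value between $1.2$ and $1.8$, whose $q$--length is at most the right side of \eqref{around}. This level set separates the connected set $V_K/G_K$ from the ideal boundary of the disk. So one of its components, say $\zeta$, bounds a Jordan domain $V$ containing $V_K/G_K$.

If $G_K$ is trivial, the Fej\'er--Riesz inequality gives $\tau_K\leq\frac12\ell_q(\zeta)$. Otherwise $q$ has at worst a simple pole at the puncture, and becomes holomorphic on the double cover of $V$ branched there. The same inequality joins every point of $V$ to the puncture by a path of $q$--length at most $\ell_q(\zeta)$. Small loops about the puncture have arbitrarily small $q$--length, so $\tau_K\leq2\ell_q(\zeta)$. This proves \eqref{around}.

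Summing \eqref{around} over the orbits and using the bound on overlaps,
\[
\sum_K\tau_K\leq\kappa^C\int_Y\langle q\rangle\,\dee A\leq\kappa^C(2\pi\kappa)^{1/2}\|q\|^{1/2}. \qedhere
\]
\end{proof}

\section{The Uniform Bounded Image Theorem}\label{main}

\begin{theorem}\label{mainthm}
There is a universal $C$ such that $\dee_\T\big(\sigma_M(X),\overline\Sigma\big)\leq C\log\kappa$ for all $M$ and all $X$ in $\T(\Sigma)$.
\end{theorem}

\begin{proof}
It is enough to bound $\dee_\T(Z,Y)$, and there is nothing to prove if $Z$ is a thrice--punctured sphere. Let $\alpha$ be an essential nonperipheral simple closed curve. Let $\varphi$ be its Jenkins--Strebel differential on $Z$, with cylinder of height $H$. Let $q$ be its Jenkins--Strebel differential on $Y$, with cylinder of circumference $L$. We will prove that
\begin{equation}\label{goal}
HL\leq\kappa^C\,\|\varphi\|^{1/2}\|q\|^{1/2}.
\end{equation}
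By \eqref{js}, this says that $\Ext_Y(\alpha)\leq\kappa^{2C}\Ext_Z(\alpha)$, and the theorem follows from \eqref{kerckhoff}.

\medskip\noindent\textit{A net.}
Take a locally finite $G$--invariant triangulation of $\Omega$ by triangles of hyperbolic diameter less than $\eta/2$. Choose a point inside each triangle, invariantly, to obtain a set $\cY$. For $y$ in $\cY$, let $a_y$ be the area of its triangle, and let $m(y)=\sup_{U(y,1)}\langle q\rangle$. For every $z$ in $\Omega$,
\begin{equation}\label{net}
\sum_{y\in U(z,\eta)}a_y\geq c\qquad\text{and}\qquad\sum_{y\in U(z,1)}a_y\leq C .
\end{equation}
Since $m(y)\leq m_q$ on the triangle of $y$, inequality \eqref{maximal} gives
\begin{equation}\label{netnorm}
\sum_{y\in\cY/G}a_y\,m(y)^2\leq C\|q\| .
\end{equation}
The conclusions of Lemma \ref{small} do not refer to a coordinate, and $G$ acts freely on $\cY$. So we may choose the families $\cD_y$ equivariantly.

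\medskip\noindent\textit{One trajectory.}
Let $\beta$ be a closed trajectory of $\varphi$, let $\widetilde\beta$ be a lift to $\Delta$, and let $\xi=f(\widetilde\beta)$. The stabilizer of $\xi$ in $G$ is generated by an element $\gamma$ representing $\alpha$. A quasiconformal map is absolutely continuous on almost every line, and the limit set of $\Gamma$ has zero area. So, for almost every $\beta$, all compact subarcs of $\xi$ are generic. Assume this.

Let $\cL$ be the set of large spots that meet $\xi$, and put
\[
E=\xi-\bigcup_{K\in\cL}V_K,\qquad\cY'=\{y\in\cY:\dee(y,E)<\eta\}.
\]
Each of $\cL$ and $\cY'$ consists of finitely many $\langle\gamma\rangle$--orbits. These orbits are free, since $\alpha$ is not peripheral. We claim that
\begin{equation}\label{chain}
L\leq\sum_{K\in\cL/\langle\gamma\rangle}\tau_K+C\sum_{y\in\cY'/\langle\gamma\rangle}a_y\,m(y).
\end{equation}

To see this, let $\xi_n$ consist of $n$ consecutive periods of $\xi$. As trajectories of $q$ minimize distance, the ends of $\xi_n$ are at $\dee_q$--distance at least $nL-O(1)$, where $O(1)$ is independent of $n$. Let $\{z_i\}$ be a maximal $2\eta$--separated subset of $E\cap\xi_n$. The arc $\xi_n$ is covered by the open sets $U(z_i,2\eta)$ and $V_K$ with $K\in\cL$, so its $\dee_q$--diameter is at most the sum of the diameters of those that meet it.

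The $\dee_q$--diameter of $U(z_i,2\eta)$ is at most $4\eta\,m(y)$ for every $y$ in $\cY\cap U(z_i,\eta)$. By \eqref{net}, it is thus at most $C\sum_{y\in U(z_i,\eta)}a_y\,m(y)$. The disks $U(z_i,\eta)$ are disjoint. Finally, each $\langle\gamma\rangle$--orbit in $\cL$ or $\cY'$ has at most $n+O(1)$ members within distance $1$ of $\xi_n$. Dividing by $n$ and letting $n$ grow gives \eqref{chain}.

Now let $y$ lie in $\cY'$. The spots in $\cL$ are at distance at least $1-\eta$ from $y$. So $\xi$ has a subarc from $U(y,\eta)$ to $\partial U(y,\frac12)$ that meets no large spot, and Lemma \ref{small} gives
\begin{equation}\label{pay}
\sum_{(D,t)\in\cD_y}t\,\#(\widetilde\beta,\partial D)\geq1 .
\end{equation}

For a disk $D$ in one of the families $\cD_y$, let $n_\beta(D)$ be the number of points of $\partial D$ lying over $\beta$. For a large spot $K$, let $n_\beta(K)$ be the number of points of $(\partial D_K\cap\Delta)/\Pi_K$ lying over $\beta$.

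The lifts of $\beta$ are disjoint, and correspond to the cosets of $\langle\gamma\rangle$. So the sum of $\#(\widetilde\beta,\partial D)$ over the translates of $(y,D)$, taken modulo $\langle\gamma\rangle$, is $n_\beta(D)$. A lift of $\beta$ has two distinct ideal endpoints, so if it meets $D_K$ it meets $\partial D_K$. The number of $\langle\gamma\rangle$--orbits in $\cL\cap GK$ is therefore at most $n_\beta(K)$. Inserting \eqref{pay} into \eqref{chain}, we obtain
\begin{equation}\label{one}
L\leq\sum_{K}\tau_K\,n_\beta(K)+C\sum_{y\in\cY/G}a_y\,m(y)\sum_{(D,t)\in\cD_y}t\,n_\beta(D),
\end{equation}
where the first sum is over the $G$--orbits of large spots.

\medskip\noindent\textit{All trajectories.}
We integrate \eqref{one} with respect to the transverse measure on the closed trajectories, whose total mass is $H$. The integral of the number of intersections of $\beta$ with a smooth curve is at most the $\varphi$--length of that curve. Let $\omega=m_\varphi^2\,\dee A$, which has mass at most $C\|\varphi\|$ on $Z$ by \eqref{maximal}.

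For a large spot $K$, the interior of $D_K/\Pi_K$ embeds in $Z$. So Lemma \ref{circles} gives $\int n_\beta(K)\,\dee\beta\leq\kappa^C\|\varphi\|^{1/2}$. By Lemma \ref{large}, the first term of \eqref{one} contributes at most $\kappa^C\|\varphi\|^{1/2}\|q\|^{1/2}$.

For $(D,t)$ in $\cD_y$, Lemma \ref{circles} and the first part of Lemma \ref{small} give $\int n_\beta(D)\,\dee\beta\leq\kappa^C\omega(D)^{1/2}$. By the second part of Lemma \ref{small}, the second term of \eqref{one} contributes at most
\begin{multline*}
\kappa^C\sum_{y\in\cY/G}a_y\,m(y)\,\omega\big(f^{-1}U(y,1)\big)^{1/2}\\
\leq\kappa^C\Big(\sum_{y\in\cY/G}a_y\,m(y)^2\Big)^{1/2}\Big(\sum_{y\in\cY/G}a_y\,\omega\big(f^{-1}U(y,1)\big)\Big)^{1/2}.
\end{multline*}
The first sum on the right is at most $C\|q\|$ by \eqref{netnorm}. The second equals
\[
\int_Z\ \sum_{y\in U(f(z),1)}a_y\ \dee\omega(z),
\]
which is at most $C\|\varphi\|$ by \eqref{net}. This proves \eqref{goal}.
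\end{proof}

\section{Volume estimate}\label{volume}

\begin{theorem}[Effective Volume Estimate]
If $\Sigma$ is closed and $M$ has volume $V$, then $\diam(\sigma_M)\leq C\log(2+V)$, and every surface in the image of $\sigma_M$ has injectivity radius at least $(2+V)^{-C}$.
\end{theorem}
\begin{proof}
Miyamoto \cite{miyamoto} proves that $V\geq c\,\area(\Sigma)$. So $\kappa\leq1+CV$, and the first statement follows from Theorem \ref{mainthm}.

Let $\ell$ be the length of a shortest closed geodesic on $\Sigma$. In the double of $M$, this geodesic is simple and its holonomy is a pure translation. Let $\epsilon_3$ be the Margulis constant. When $\ell$ is small, the geodesic has an embedded tube of radius $r$, where $\cosh r\,\sinh(\ell/2)=\sinh(\epsilon_3/2)$. The tube has volume $\pi\ell\sinh^2r\geq c/\ell$. In all cases, then, $\ell\geq c/(1+V)$. By Wolpert's inequality \cite{wolpert}, moving a Teichm\"uller distance $d$ changes hyperbolic lengths by a factor of at most $e^{2d}$. The second statement now follows from the first.
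\end{proof}

\section{No better bound}\label{sharpness}

If $\mu$ is the Beltrami coefficient of $f$, then $Y$ is the point of $\T(Z)$ represented by the restriction of $\mu$ to $\Delta$. Every $\Gamma$--invariant $\mu$ of norm less than one arises from some $X$.

\begin{theorem}[Logarithmic Flexibility]
For every $g\geq2$ there is a compact $M$, of volume at most $4g$, whose totally geodesic boundary is connected of genus $g$ and for which $\diam(\sigma_M)\geq\frac14\log g-1$.
\end{theorem}
\begin{proof}
For every $g\geq2$, Frigerio, Martelli, and Petronio \cite{fmp} construct compact orientable hyperbolic manifolds with connected geodesic boundary of genus $g$ from $g$ regular truncated tetrahedra with dihedral angle $\vartheta=\pi/(3g)$. Each tetrahedron has volume less than $4$. The internal edges meet the boundary orthogonally, and their length $\ell$ satisfies $\cosh\ell=\cos\vartheta/(2\cos\vartheta-1)$. Thus
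\[
\frac{\ell^2}{2}\leq\frac{1-\cos\vartheta}{2\cos\vartheta-1}\leq\frac{\vartheta^2}{2(\sqrt3-1)},
\]
and $\ell\leq2/g$. Let $M$ be such a manifold. We may assume that $g>8$.

Normalize $\Gamma$ so that $\Delta$ is the unit disk and $D=\{|z|\leq e^{-\ell}\}$ is the closure of a component of the domain of discontinuity. The disk $D'=\{|z|<e^{-2\ell}\}$ is the reflection in $\partial D$ of the interior of $D_0$. A nontrivial element of the stabilizer of $D$ commutes with this reflection and moves $D_0$ off itself. So $D'$ is disjoint from its other $\Gamma$--translates.

Let $Q=(4\ell)^{-1/2}>1$ and $k=(Q-1)/(Q+1)$. Let $\mu$ equal $k$ on $D'$, extend it $\Gamma$--invariantly, and let it vanish elsewhere. Let $Q_0$ be the least dilatation of a quasiconformal map of $\Delta$ with the boundary values determined by $\mu|_\Delta$, so that $\dee_\T(Z,Y)\geq\frac12\log Q_0$. As in \cite{kent}, we apply Reich and Strebel's inequality \cite[Section 4.9]{gl} to the quadratic differential $\dee z^2/\pi$:
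\[
\frac1{Q_0}\leq\frac1\pi\iint_\Delta\frac{|1-\mu|^2}{1-|\mu|^2}\,\dee x\,\dee y\leq\frac1Q+Q\,(1-e^{-4\ell})\leq4\sqrt\ell .
\]
Hence $\dee_\T(Z,Y)\geq\frac14\log(g/32)\geq\frac14\log g-1$.
\end{proof}

These examples also show that the logarithm in the Effective Volume Estimate has the right order. Finally, every boundary component must be taken into account in $\kappa$.

\begin{proposition}
Let $M$ be compact and let $S$ be a component of $\Sigma$. There are finite covers $M_n$ of $M$, to which $S$ lifts homeomorphically, such that the diameter of the $S$--coordinate of $\sigma_{M_n}$ tends to infinity.
\end{proposition}
\begin{proof}
Let $Z=\overline S$. Let $Z'\subset Z$ be the image of the part of the domain of discontinuity of $\Gamma$ that lies in $\Delta$. This open set has full measure, and we exhaust it by compact sets $E_n$. The boundary subgroup $\Gamma_0$ is separable in $\Gamma$ \cite{ln}. So it lies in a subgroup $\Gamma_n$ of finite index such that $E_n$ embeds in the conformal boundary of $\Gamma_n$. Let $M_n$ be the corresponding cover.

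Let $\mu$ be any Beltrami differential on $Z$ of norm less than one. Its restriction to $E_n$ extends by zero to the conformal boundary of $\Gamma_n$. The induced differential $\mu_n$ on $Z$ agrees with $\mu$ on $E_n$ and has no greater norm. So $\mu_n\to\mu$ boundedly almost everywhere, and $[\mu_n]\to[\mu]$ in $\T(Z)$. Every point of $\T(Z)$ is thus a limit of values of the $S$--coordinates of the $\sigma_{M_n}$.
\end{proof}

\end{document}
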